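\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\CalX}{\mathcal{X}}
\newcommand{\CalY}{\mathcal{Y}}
\newcommand{\CalU}{\mathcal{U}}
\newcommand{\CalM}{\mathcal{M}}
\newcommand{\CalC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\curl}{curl}

\title{Statistical solutions of Newton's equations for the infinite Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract:} We construct the Newtonian dynamics of infinitely many charges in a uniform neutralizing background in every dimension $d\ge2$, for point charges as well as extended ones. Each translation invariant initial distribution of finite energy per volume gives rise to a global trajectory statistical solution, so almost every initial configuration has a global evolution. The solutions are limits of periodic systems, and the passage to the limit follows the treatment of the inviscid limit by Wagner and Wiedemann in \cite{WW}. In thermal equilibrium we obtain solutions that preserve the Gibbs state. For extended charges, and for point charges in $d\geq4$, these are unique in a class of Yudovich type and define a deterministic flow.
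\end{abstract}

\section{Introduction and main results}

We consider the \emph{one-component plasma}, or classical jellium: infinitely many identical charges in $\R^d$, $d\ge2$, which move in a uniform background of the opposite sign. If mass, charge and background density are set to one, Newton's equations are
\begin{equation}\label{eq:newton}
\ddot x_j=-\lim_{R\to\infty}\sum_{k\ne j}\nabla g^R(x_j-x_k).
\end{equation}
Here $g$ is the Coulomb potential between two point charges or two rigid charge clouds, and $g^R$ is a radial truncation of $g$ at distance of order $R$, defined in Section~\ref{sec:gas}. The background drops out by symmetry. The force decays like $|x|^{1-d}$, so the sum is far from absolutely convergent. It has to be shown that it keeps a meaning once the particles move.

The problem of constructing the time evolution of an infinite classical system goes back to Lanford \cite{La68}. Equilibrium dynamics were obtained by Lanford \cite{La75} and by Marchioro, Pellegrinotti and Presutti \cite{MPP}, among others. Away from equilibrium, Fritz and Dobrushin \cite{FD} treated two dimensions, and Caglioti, Marchioro and Pulvirenti \cite{CMP} treated bounded potentials of finite range in three dimensions. The latter result was extended to rapidly decaying potentials in \cite{CMS}. Siegmund-Schultze \cite{SS} proved existence in every dimension for almost every configuration of a translation invariant state of finite specific energy. All these works require an absolutely summable force.

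Coulomb systems were treated in one dimension, where the force does not depend on the distance, by Marchioro and Pulvirenti \cite{MP}. In higher dimensions there is an extensive static theory (see \cite{Le,RS}), and there are constructions of stochastic, first order dynamics \cite{Os,OO}. Time-dependent sum rules for charged fluids take the Hamiltonian evolution for granted (see \cite{Ma}). To the best of our knowledge, its existence has remained open for every $d\ge2$, even in equilibrium.

We approach this problem through \emph{trajectory statistical solutions}, that is, probability measures on a space of trajectories which are carried by solutions. The notion comes from fluid dynamics \cite{VF} and was put in abstract form by Bronzi, Mondaini and Rosa \cite{BMR}. Wagner and Wiedemann \cite{WW} obtained such solutions of the Euler equations in the inviscid limit by three steps. They confine the approximating trajectories to compact sets which do not depend on the viscosity, take a weak limit of the measures, and identify each point of its support as a limit of deterministic solutions. We use the same steps for the thermodynamic limit, with the inverse size and the inverse screening length of a periodic system in the role of the viscosity.

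Our main results are the following three.
\begin{enumerate}[I)]
\item For every translation invariant distribution $\mu_0$ of positions and velocities with finite energy density $e(\mu_0)$, there is a translation invariant trajectory statistical solution $\rho$ of \eqref{eq:newton} on $[0,\infty)$ with $\rho_0=\mu_0$ and
\[
e(\rho_t)\le e(\mu_0)\quad\text{for almost every }t\geq 0.
\]
In particular, $\mu_0$-almost every configuration is the initial value of a global solution, along which point charges never collide (Theorem~\ref{thm:cauchy}).
\item Let $\mu_\beta$ be any thermodynamic limit of the canonical Gibbs measures of the periodic plasma at inverse temperature $\beta>0$. Along a subsequence, the periodic equilibrium dynamics converge to a stationary trajectory statistical solution with $\rho_t=\mu_\beta$ for all $t$ (Theorem~\ref{thm:gibbs}).
\item If the charges are extended, or if $d\ge4$, the solution in II) is unique in a class of Yudovich type, and it is given by a deterministic flow which preserves $\mu_\beta$ (Theorem~\ref{thm:flow}).
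\end{enumerate}
Result I) covers, for instance, Poisson distributed point charges in $\R^3$ released from rest. We do not prove uniqueness for point charges in $d=2,3$, nor for general initial distributions.

Apart from \cite{WW}, the closest earlier work is \cite{SS}. There, as in the homogeneous statistical solutions of Vishik and Fursikov \cite{VF}, translation invariance replaces local energy estimates, and we use it for the same purpose. The difficulty specific to \eqref{eq:newton} is the field generated by distant charges. The energy bounds its mean square, but a part of it could escape to infinite wavelength and reappear in the limit as a uniform force. We rule this out by showing that the long waves perform plasma oscillations, up to an error which the energy controls.

Several further ingredients are borrowed. The splitting of the energy by smearing the charges is classical, and we use it in the form of \cite{RS}. The averaging argument in Lemma~\ref{lem:corr} is the one used by Thoma \cite{Th}. The proof of uniqueness adapts the arguments of Yudovich \cite{Yu}, Loeper \cite{Lo} and Miot \cite{Mi} to homogeneous random fields.

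The rest of the introduction fixes the model and the framework. Section~\ref{sec:traj} contains the thermodynamic limit and the proof of I). Section~\ref{sec:eq} contains the proofs of II) and III).

\subsection{Preliminaries on the Coulomb gas}\label{sec:gas}

Let $G$ be the fundamental solution of $-\Delta$ on $\R^d$, let $B_r$ be the open ball of radius $r$ about the origin, and let $Q=(0,1)^d$. Fix a smooth, radial, radially non-increasing probability density $\eta$ with $\{\eta>0\}=B_{1/2}$. We write $\eta_R=R^{-d}\eta(\cdot/R)$ and $\theta=\eta*\eta$. Fix also $\varepsilon\in[0,1)$ and put
\[
g=G\ \text{ if }\varepsilon=0\quad(\text{point charges}),\qquad
g=\varepsilon^{-d}\theta(\cdot/\varepsilon)*G\ \text{ if }\varepsilon>0\quad(\text{extended charges}).
\]
For $R\ge1$ we define
\[
g^R=g-\eta*\eta_R*G,\qquad W=g^1 .
\]
By Newton's theorem, $g^R$ vanishes outside $B_{(R+1)/2}$. For $|x|>\varepsilon$, $\nabla g^R(x)$ is $\nabla G(x)$ times a radial cut-off which tends to one as $R\to\infty$. The potential $W$ is radial, non-increasing, positive in $B_1$ and zero outside. It is smooth if $\varepsilon>0$. If $\varepsilon=0$, then $W-G$ is smooth and we set $W(0)=\infty$. In both cases
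\begin{equation}\label{eq:W}
|x|\,|\nabla W(x)|\le C\big(W(x)+\one_{B_1}(x)\big).
\end{equation}
Constants $C$ may depend on $d$, $\eta$ and $\varepsilon$ throughout.

A \emph{configuration} is a counting measure $\omega=\sum_j\delta_{(x_j,v_j)}$ on $\R^d\times\R^d$ with finitely many positions $x_j$ in each bounded set. Its smeared charge and current are
\[
q=\sum_j\eta(\cdot-x_j),\qquad J=\sum_jv_j\,\eta(\cdot-x_j).
\]

\begin{defi}\label{def:field}
A smooth vector field $E$ is an \emph{electric field} of $\omega$ if $\curl E=0$, $\diverg E=q-1$ and $(\eta_R*E)(x)\to0$ as $R\to\infty$ for every $x\in\R^d$.
\end{defi}

\begin{lem}\label{lem:field}
A configuration has at most one electric field. If it has one, and if its positions are distinct in the case $\varepsilon=0$, then for every $j$
\begin{equation}\label{eq:force}
-\lim_{R\to\infty}\sum_{k\ne j}\nabla g^R(x_j-x_k)=-\sum_{k\ne j}\nabla W(x_j-x_k)+(\eta*E)(x_j).
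\end{equation}
\end{lem}

\begin{proof}
The integrable function $K_R=G-\eta_R*G$ has compact support and satisfies $-\Delta K_R=\delta_0-\eta_R$. Since $\Delta E=\nabla q$, we obtain
\begin{equation}\label{eq:KR}
E-\eta_R*E=-\nabla K_R*q .
\end{equation}
Letting $R\to\infty$ determines $E$. Moreover, $\eta*(K_R-K_1)=g^R-W$, so that
\[
\eta*E-\eta_R*E=-\sum_k\nabla(g^R-W)(\cdot-x_k).
\]
At $x_j$ the term $k=j$ vanishes, because $g^R-W$ is smooth and radial. This gives \eqref{eq:force}.
\end{proof}

By \eqref{eq:KR}, the electric field depends measurably on $\omega$ and commutes with translations. We call a probability measure \emph{homogeneous} if it is invariant under all translations of space.

\begin{defi}
A homogeneous distribution $\mu$ of configurations has \emph{finite energy} if $\mu$-almost every configuration has an electric field and
\[
e(\mu):=\frac12\int\Big[\sum_{x_j\in Q}\Big(|v_j|^2+\sum_{k\ne j}W(x_j-x_k)\Big)+\int_Q|E|^2\,dx\Big]\,d\mu<\infty .
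\]
\end{defi}

\begin{remark}
Suppose that $q-1$ is centred and that its spectral measure $S$ satisfies $S(\{0\})=0$ and $\int|k|^{-2}\,dS(k)<\infty$. Then the multiplier $-ik/|k|^2$ defines an electric field of finite variance. For the Poisson process of intensity one, $S$ is a multiple of $|\hat\eta|^2\,dk$. With independent velocities of finite variance, this process therefore has finite energy if $d\ge3$.
\end{remark}

Our approximations are \emph{periodic systems}. Let $L\ge4$ and $\kappa\ge0$. Consider $N$ particles on $\T_L=(\R/L\mathbb Z)^d$, which we identify with a periodic configuration in $\R^d$, and put $\bar q=N/L^d$. Let $\varphi$ be the periodic solution with mean zero of $(\kappa^2-\Delta)\varphi=q-\bar q$. The particles move according to
\begin{equation}\label{eq:per}
\ddot x_j=-\sum_{k\ne j}\nabla W(x_j-x_k)+(\eta*E)(x_j),\qquad E=-\nabla\varphi .
\end{equation}
This system is Hamiltonian with
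\[
H=\frac12\sum_{j=1}^N|v_j|^2+\sum_{1\le j<k\le N}W(x_j-x_k)+\frac12\int_{\T_L}\big(|E|^2+\kappa^2\varphi^2\big)\,dx,
\]
where differences are taken on the torus. All terms are non-negative, so solutions with $H<\infty$ are global. If $\kappa=0$, the potential part of $H$ agrees up to a constant with $\sum_{j<k}g_L(x_j-x_k)$, where $g_L$ is the periodic version of $g$ with mean zero. This is the usual periodic plasma.

If $l$ particles lie in a cube of diameter at most $1/2$, their $W$-energy is at least $c\,l(l-1)$. Partitioning $\T_L$ into such cubes of comparable size, we find
\begin{equation}\label{eq:pairs}
\#\{(j,k):|x_j-x_k|<1\}+\int_{\T_L}q^2\,dx\le C(H+N).
\end{equation}
We will combine this with
\begin{equation}\label{eq:J}
|J|\le\sum_j|v_j|\,\eta(\cdot-x_j)\le q^{1/2}\Big(\sum_j|v_j|^2\eta(\cdot-x_j)\Big)^{1/2}.
\end{equation}
The same two arguments show that, under a distribution of finite energy, $q(0)\in L^2$ and the middle term of \eqref{eq:J} at the origin lies in $L^{4/3}$. Furthermore $\Ex\, q(0)=1$, since $\diverg E$ is centred.

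\subsection{Preliminaries on the framework of statistical solutions}

Let $\Gamma=C^1([0,\infty);\R^d)$, with locally uniform convergence of paths and velocities. The function $\ell(\gamma)=\min_{t\ge0}\max\{t,|\gamma(t)|\}$ is continuous on $\Gamma$, and $\ell(\gamma)\le m$ means that $\gamma$ visits $\overline B_m$ during $[0,m]$. The trajectory space $\CalX$ consists of the counting measures $\xi=\sum_j\delta_{\gamma_j}$ on $\Gamma$ which are finite on each set $\{\ell\le m\}$. It carries the topology generated by the integrals of bounded continuous functions supported in one of these sets. The space $X$ of configurations is topologized in the same way, with the sets $\{|x|\le m\}$. Both spaces are Polish \cite[Appendix A2.6 and Section 9.1]{DVJ}. Translations in space, forward shifts in time and the evaluations
\[
\Pi_t:\CalX\to X,\qquad \xi\mapsto\sum_j\delta_{(\gamma_j(t),\dot\gamma_j(t))},
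\]
are continuous.

\begin{defi}\label{def:sol}
We denote by $\CalU$ the set of all $\xi\in\CalX$ such that
\begin{enumerate}[i)]
\item every path lies in $H^2_{loc}([0,\infty))$, and if $\varepsilon=0$, no two particles are ever at the same position;
\item for almost every $t$, the configuration $\Pi_t\xi$ has an electric field and \eqref{eq:newton} holds for all $j$.
\end{enumerate}
A Borel probability measure $\rho$ on $\CalX$ is a \emph{trajectory statistical solution} if some Borel subset of $\CalU$ has $\rho$-measure one. We write $\rho_t=\Pi_t\rho$.
\end{defi}

The following lemma is proved in \cite[Section 2.2]{WW}.

\begin{lem}\label{lem:supp}
Let finite Borel measures $\pi^n$ on a compact metric space converge weakly to $\pi$. Then every point of $\supp\pi$ is the limit of a sequence of points $z^n\in\supp\pi^n$.
\end{lem}

For a homogeneous random field $f$, we write $\|f\|_p=(\Ex|f(0)|^p)^{1/p}$. If $f$ has period $L$, then $\|f\|_p^p$ is also the expected average of $|f|^p$ over $\T_L$. We will use these standard facts.
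\begin{enumerate}[(F1)]
\item If $\|f\|_p<\infty$ with $1\le p<\infty$, the averages of $f$ over $B_R$ converge almost surely and in $L^p$ to a translation invariant limit. For $p\ge2$, the centred maximal function satisfies $\|\CalM f\|_p\le C\|f\|_p$ with $C=C(d)$ \cite{Wi}. As $\eta$ is a mixture of uniform distributions on balls, the convergence extends to $(\eta_R*f)(0)$ for continuous $f$.
\item The operators $\partial_i\partial_j\Delta^{-1}$ are bounded on $L^p(\R^d)$ and on $L^p(\T_L)$ for $1<p<\infty$, uniformly in $L$. For $p\geq2$ their norms are at most $Cp$ \cite{St}.
\item For $f\in C^1(\R^d)$, we have $|f(x)-f(y)|\le C|x-y|\,(\CalM|\nabla f|(x)+\CalM|\nabla f|(y))$ \cite{Ha}.
\item For a homogeneous particle system and non-negative weights $a_j$ which are unchanged when the whole system is translated, put $\langle a_j\rangle=\Ex\sum_{x_j\in Q}a_j$. The Campbell formula and the mass transport principle \cite{LP} give
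\[
\langle a_j\,(\eta*f)(x_j)\rangle=\Ex\Big[f(0)\sum_ja_j\eta(x_j)\Big],\qquad
\Big\langle\sum_ka_{jk}\Big\rangle=\Big\langle\sum_ka_{kj}\Big\rangle
\]
for jointly homogeneous $f\ge0$ and for pair weights $a_{jk}\ge0$. For a system of paths, $\langle a_j\rangle$ does not depend on the time at which the condition $x_j\in Q$ is imposed.
\end{enumerate}

\section{Trajectory statistical solutions of the Coulomb gas}\label{sec:traj}

In this section we pass to the limit in periodic systems. We first find compact sets of trajectories which do not depend on $L$ and $\kappa$. Then we estimate the field at large scales. The last subsection combines both results and treats the Cauchy problem.

A \emph{periodic ensemble} is a solution of \eqref{eq:per} whose initial configuration is random and homogeneous, with $\bar q\le2$ and $h:=L^{-d}\Ex H<\infty$. During the construction we keep the field as a second unknown. Extended by zero to negative times, it is an element of the Polish space $\CalY=H^{-1}_{loc}(\R\times\R^d;\R^d)$, in which bounded subsets of $L^2_{loc}$ are relatively compact.

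\subsection{Compact sets of trajectories}

Let $\Lambda=(\Lambda_m)_{m\in\N}$ be a sequence of positive numbers. We call a solution $(\xi,E)$ of a periodic system \emph{$\Lambda$-bounded} if for every $m\in\N$
\begin{enumerate}[a)]
\item at most $\Lambda_m$ paths satisfy $\ell(\gamma)\le m$, and each of them has $\int_0^m|\dot\gamma|^2\,dt\le\Lambda_m$;
\item $\displaystyle\int_0^m\Big[\sum_{\gamma_j(t)\in B_m}\sum_{k\ne j}W(\gamma_j-\gamma_k)+\int_{B_m}\big(|E|^2+\kappa^2\varphi^2\big)\,dx\Big]\,dt\le\Lambda_m$.
\end{enumerate}
A pair $(\xi,E)\in\CalX\times\CalY$ is a \emph{local solution} if $E\in L^2_{loc}$, if i) of Definition~\ref{def:sol} holds, and if for almost every $t$
\begin{equation}\label{eq:local}
\curl E=0,\qquad\diverg E=q-1,\qquad\ddot\gamma_j=-\sum_{k\ne j}\nabla W(\gamma_j-\gamma_k)+(\eta*E)(\gamma_j)\ \text{ for all }j.
\end{equation}
By Lemma~\ref{lem:field}, such a $\xi$ belongs to $\CalU$ as soon as $E(t)$ satisfies the condition at infinity in Definition~\ref{def:field} for almost every $t$.

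\begin{lem}\label{lem:compact}
Let $(\xi^n,E^n)$ be $\Lambda$-bounded solutions of periodic systems with arbitrary parameters $L_n$, $\kappa_n$. Then a subsequence converges in $\CalX\times\CalY$. If $\kappa_n\to0$ and $\bar q_n\to1$, the limit is a local solution.
\end{lem}

\begin{proof}
By b), we may assume that $E^n\to E$ in $\CalY$ and weakly in $L^2_{loc}$. Leaving aside the trivial case of empty systems, we number the paths of $\xi^n$ so that $\ell(\gamma^n_j)$ is non-decreasing in $j$. Then $\ell(\gamma_j^n)>m$ for $j>\Lambda_m$. By a) and the Arzel\`a--Ascoli theorem, there is a subsequence along which, for each $j$, either $\ell(\gamma^n_j)\to\infty$ or $\gamma_j^n$ converges locally uniformly to a path $\gamma_j$. Only finitely many of the limits visit a given ball in a given finite time.

Next we improve this convergence. Fix a time $t_0$ and a point $x_0$ for which the finite set $\CalC=\{j:\gamma_j(t_0)=x_0\}$ is not empty. There are $r>0$ and a compact neighbourhood $I$ of $t_0$ in $[0,\infty)$ such that, for large $n$ and $t\in I$,
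\[
|\gamma^n_j(t)-x_0|<r\ \text{ for }j\in\CalC,\qquad|\gamma^n_j(t)-x_0|>2r\ \text{ for }j\notin\CalC .
\]
By a) and b), the external forces
\[
f^n_j=-\sum_{k\notin\CalC}\nabla W(\gamma^n_j-\gamma^n_k)+(\eta*E^n)(\gamma^n_j),\qquad j\in\CalC,
\]
are bounded in $L^2(I)$. The energy of the cluster,
\[
H^n_\CalC=\frac12\sum_{j\in\CalC}|\dot\gamma^n_j|^2+\sum_{j,k\in\CalC,\ j<k}W(\gamma^n_j-\gamma^n_k),
\]
is bounded in $L^1(I)$ by a) and b). So is its derivative $\sum_{j\in\CalC}\dot\gamma_j^n\cdot f^n_j$. Hence $H^n_\CalC$ is bounded in $L^\infty(I)$. If $\varepsilon=0$, this bounds the distances within $\CalC$ from below, and so $\CalC$ has only one element.

For every $\varepsilon$, it follows that $\ddot\gamma^n_j$ is bounded in $L^2(I)$ for $j\in\CalC$. As $t_0$ and $x_0$ were arbitrary, $\gamma^n_j\to\gamma_j$ in $\Gamma$ and weakly in $H^2_{loc}$. Therefore $\xi^n\to\xi=\sum_j\delta_{\gamma_j}$ in $\CalX$, and $\xi$ satisfies i) of Definition~\ref{def:sol}.

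Finally we pass to the limit in \eqref{eq:per}. The sums of $\nabla W$ converge locally uniformly in time. Since $\eta(\gamma^n_j(t)-x)$ converges locally uniformly in $(t,x)$, the term $(\eta*E^n)(\gamma^n_j)$ converges weakly in $L^2_{loc}$ to $(\eta*E)(\gamma_j)$. We also have $\curl E^n=0$ and $\diverg E^n=q^n-\bar q_n-\kappa_n^2\varphi^n$. Here $q^n\to q$ locally uniformly, and b) gives $\kappa_n^2\varphi^n\to0$ in $L^2_{loc}$ if $\kappa_n\to0$. This proves \eqref{eq:local}.
\end{proof}

\begin{lem}\label{lem:prob}
For all $h_0,\tau>0$ there is a sequence $\Lambda$ such that every periodic ensemble with $h\le h_0$ is $\Lambda$-bounded with probability at least $1-\tau$.
\end{lem}

\begin{proof}
Fix $m$. For the $N$ particles of one cell, put $a_j=\int_0^m|v_j|^2\,dt$, so that $\sum_ja_j\le2mH$. The set of $z\in\R^d$ with $\ell(\gamma_j+z)\le m$ is the closed $m$-neighbourhood of a curve of length at most $\sqrt{ma_j}$. Its volume is therefore at most $C_m(1+\sqrt{a_j})$. We average over a translation of the ensemble in $[0,L)^d$ and sum over the periodic copies of each path. For $\lambda\ge1$, this yields
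\begin{align*}
\Ex\,\#\{\gamma:\ell(\gamma)\le m\}&\le C_mL^{-d}\,\Ex\sum_{j=1}^N(1+\sqrt{a_j})\le C_m'(1+h_0),\\
\Ex\,\#\Big\{\gamma:\ell(\gamma)\le m,\ \int_0^m|\dot\gamma|^2\,dt>\lambda\Big\}&\le2C_m\lambda^{-1/2}L^{-d}\,\Ex\sum_{j=1}^Na_j\le C_m'h_0\lambda^{-1/2}.
\end{align*}
By homogeneity, the left-hand side of b) has expectation at most $2m|B_m|h_0$. Markov's inequality now provides $\Lambda_m$ such that a) and b) hold for this $m$ with probability at least $1-2^{-m}\tau$.
\end{proof}

\subsection{The field at large scales}

For a periodic ensemble and $R\ge1$, we write $E_R=\eta_R*E$ and $J_R=\eta_R*J$, and we denote the average of $J$ over $\T_L$ by $\bar J$. Let $P_\kappa=-\nabla(\kappa^2-\Delta)^{-1}\diverg$. This operator annihilates constants and is a contraction on $L^2(\T_L)$. For $\kappa>0$ we have
\[
P_\kappa=P_0\big(1-\kappa^2(\kappa^2-\Delta)^{-1}\big),
\]
and $\kappa^2(\kappa^2-\Delta)^{-1}$ is the convolution with a probability density. By (F2), $P_\kappa$ is thus bounded on $L^{8/7}(\T_L)$, uniformly in $\kappa$ and $L$.

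\begin{lem}\label{lem:osc}
For every periodic ensemble with $h\le h_0$, all $R\ge1$ and all $t\ge0$,
\begin{equation}\label{eq:osc}
E_R(t)=E_R(0)-\int_0^tP_\kappa J_R\,ds,\qquad J_R(t)=J_R(0)+\bar q\int_0^t\eta*E_R\,ds+Z_R(t),
\end{equation}
where $\|Z_R(t)\|_{8/7}\le C(1+t)R^{-1/2}$. Consequently,
\begin{equation}\label{eq:low}
\sup_{0\le t\le T}\|E_R(t)\|_{8/7}\le C_T\big(\|E_R(0)\|_{8/7}+\|J_R(0)-\bar J(0)\|_{8/7}+R^{-1/2}\big).
\end{equation}
The constants depend on $h_0$, but not on $L$, $\kappa$ or $R$.
\end{lem}

\begin{proof}
The continuity equation $\partial_tq=-\diverg J$ gives $\partial_tE=-P_\kappa J$, which is the first identity. For the second one, let $\psi$ be the periodization of $\eta*\eta_R$. Then $\|\nabla\psi\|_{L^1(\T_L)}\le C/R$ and $J_R=\sum_{j=1}^Nv_j\psi(\cdot-x_j)$. By \eqref{eq:per},
\begin{align*}
\partial_tJ_R={}&-\sum_jv_j\,\big(v_j\cdot\nabla\psi(\cdot-x_j)\big)-\sum_{j<k}\nabla W(x_j-x_k)\big[\psi(\cdot-x_j)-\psi(\cdot-x_k)\big]\\
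&+\sum_j\int\eta(y-x_j)E(y)\big[\psi(\cdot-x_j)-\psi(\cdot-y)\big]\,dy+\psi*(qE).
\end{align*}
The norms in $L^1(\T_L)$ of the first three terms are at most $C/R$ times
\[
\sum_j|v_j|^2,\qquad\sum_{j<k}|x_j-x_k|\,|\nabla W(x_j-x_k)|,\qquad\int_{\T_L}q|E|\,dx,
\]
respectively. Each of these quantities is bounded by $C(H+N)$, by \eqref{eq:W} and \eqref{eq:pairs}. In the last term we insert $q=\bar q+\diverg E+\kappa^2\varphi$ and use $E=-\nabla\varphi$:
\[
qE=\bar qE+\diverg\Big(E\otimes E-\tfrac12\big(|E|^2+\kappa^2\varphi^2\big)\mathrm{Id}\Big).
\]
The tensor has $L^1$ norm at most $CH$, and $\psi*E=\eta*E_R$. Hence the second identity holds with $\|Z_R(t)\|_1\le Ct/R$.

On the other hand, $\|E(t)\|_2+\|J(t)\|_{4/3}\le C$ by \eqref{eq:pairs}, \eqref{eq:J} and conservation of energy. The identity itself then shows that $\|Z_R(t)\|_{4/3}\le C(1+t)$. Interpolation gives the bound in $L^{8/7}$.

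To prove \eqref{eq:low}, we substitute the second identity into the first and use $P_\kappa\bar J(0)=0$ and $\bar q\le2$. With all norms taken in $L^{8/7}$, we obtain for $t\le T$
\[
\|E_R(t)\|\le\|E_R(0)\|+C_T\Big(\|J_R(0)-\bar J(0)\|+R^{-1/2}+\int_0^t\|E_R(s)\|\,ds\Big).
\]
Gronwall's inequality concludes the proof.
\end{proof}

\subsection{The thermodynamic limit and the Cauchy problem}

\begin{thm}\label{thm:limit}
Let $(\xi^n,E^n)$ be periodic ensembles such that
\begin{enumerate}[({A}1)]
\item $h_\infty:=\limsup_nh_n<\infty$, $\kappa_n\to0$, and $\bar q_n\to1$ in probability;
\item $\lim_{R\to\infty}\limsup_{n\to\infty}\big(\|E^n_R(0)\|_{8/7}+\|J^n_R(0)-\bar J^n(0)\|_{8/7}\big)=0$.
\end{enumerate}
Then the laws of $\xi^n$ converge weakly along a subsequence to a homogeneous trajectory statistical solution $\rho$. For almost every $t$, the measure $\rho_t$ has finite energy and $e(\rho_t)\le h_\infty$.
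\end{thm}

\begin{proof}
By Lemma~\ref{lem:compact}, the closure $K_\Lambda$ of the set of all $\Lambda$-bounded periodic solutions is compact in $\CalX\times\CalY$. By Lemma~\ref{lem:prob} and Prokhorov's theorem, the laws of $(\xi^n,E^n)$ converge along a subsequence to a homogeneous probability measure $\pi$.

We claim that $\pi$ is carried by local solutions. Fix $\tau>0$ and the corresponding $\Lambda$. Choose $\delta_n\to0$ such that $|\bar q_n-1|\le\delta_n$ with probability tending to one. Let $\Omega_n$ be the event that this inequality holds and that the solution is $\Lambda$-bounded. The laws of $(\xi^n,E^n)$ restricted to $\Omega_n$ are measures on $K_\Lambda$. A further subsequence converges to a measure $\pi_\tau\le\pi$ of mass at least $1-\tau$. By Lemma~\ref{lem:supp}, each point of $\supp\pi_\tau$ is a limit of realizations from the events $\Omega_n$, and hence a local solution by Lemma~\ref{lem:compact}. As $\pi(\supp\pi_\tau)\ge1-\tau$, the claim follows.

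For $0\le a<b$, the functional
\[
\frac12\int_a^b\Big[\sum_{\gamma_j(t)\in Q}\Big(|\dot\gamma_j|^2+\sum_{k\ne j}W(\gamma_j-\gamma_k)\Big)+\int_Q|E|^2\,dx\Big]\,dt
\]
is lower semicontinuous on $\CalX\times\CalY$. Its $\pi$-integral is therefore at most $(b-a)h_\infty$. The functional $\int_0^T\int_Q|\eta_R*E|\,dx\,dt$ is lower semicontinuous as well, so \eqref{eq:low} and (A2) imply
\begin{equation}\label{eq:meanzero}
\lim_{R\to\infty}\int\!\int_0^T\!\int_Q|\eta_R*E|\,dx\,dt\,d\pi=0\qquad\text{for every }T.
\end{equation}

It remains to verify the condition at infinity. By \eqref{eq:local}, $E(t)$ is smooth for almost every $t$. We apply (F1) to $E$ and $|E|$ on the product of $(\CalX\times\CalY,\pi)$ with $(0,T)$. For almost every $(\xi,E,t)$, it follows that $(\eta_R*E)(t,0)$ converges and that the averages of $|E(t)|$ over $B_R$ remain bounded. The second fact gives $\nabla(\eta_R*E(t))=O(1/R)$ on bounded sets. Hence $(\eta_R*E)(t,x)$ has the same limit for every $x$. By \eqref{eq:meanzero} and Fatou's lemma, this limit is zero.

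Thus, for $\pi$-almost every $(\xi,E)$, the field $E(t)$ is the electric field of $\Pi_t\xi$ at almost all times, and $\xi\in\CalU$. By inner regularity, there is a $\sigma$-compact set of such pairs with full measure. Its projection to $\CalX$ is a Borel subset of $\CalU$ which carries the first marginal $\rho$ of $\pi$. The bound on $e(\rho_t)$ follows because $a$ and $b$ were arbitrary.
\end{proof}

In \cite{WW}, the initial distribution is approximated by mixtures of Dirac masses. To preserve homogeneity, we use mixtures of translation orbits of periodic configurations. Cutting out a box creates a charge defect at its boundary, and the screening parameter $\kappa$ keeps the energy of this defect small.

\begin{lem}\label{lem:approx}
Let $\mu_0$ be homogeneous and of finite energy. For $L\to\infty$ through the integers and $\kappa=L^{-1/4}$, there are periodic ensembles which satisfy (A1) and (A2) with $h_\infty\le e(\mu_0)$, and whose initial distributions converge weakly to $\mu_0$.
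\end{lem}

\begin{proof}
Draw a configuration from $\mu_0$, with charge $q$, current $J$ and electric field $E$. Keep the particles in $(1,L-1)^d$ and extend them periodically. We mark the quantities of this periodic configuration by a superscript $L$. In this proof, norms of periodic fields are computed as expected averages over $[0,L)^d$.

Choose $\chi\in C_c^\infty((0,L)^d)$ with $0\le\chi\le1$, $|\nabla\chi|\le C$ and $\chi=1$ on $[2,L-2]^d$. Define periodic fields by
\[
A=\chi E,\qquad s=q^L-1-\diverg A\qquad\text{on }[0,L)^d .
\]
Then $s=0$ on $[2,L-2]^d$, and $|s|\le C(1+q+|E|)$ on the rest of the cell. Hence $\|s\|_2^2\le C/L$. Since $\bar q^L-1$ is the average of $s$, we obtain $\bar q^L\to1$ in probability. Testing the equation for $\varphi^L$ with $\varphi^L$ gives
\[
\int_{\T_L}\big(|E^L|^2+\kappa^2(\varphi^L)^2\big)=\int_{\T_L}\big(A\cdot E^L+s\varphi^L\big),
\]
so the left-hand side is at most $\int_{\T_L}(|A|^2+\kappa^{-2}s^2)$. Removing particles does not increase the other two terms of the energy, and no $W$-interaction is created across the boundary. Therefore $h\le e(\mu_0)+CL^{-1/2}$.

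Next, $E^L=P_\kappa A-\nabla(\kappa^2-\Delta)^{-1}s$, and thus
\[
\|\eta_R*E^L\|_2\le\|\eta_R*A\|_2+CL^{-1/4}.
\]
At points of the cell whose distance from the boundary exceeds $R+2$, we have $\eta_R*A=\eta_R*E$ and $\eta_R*J^L=\eta_R*J$. The remaining layer has relative volume $O(R/L)$, and the pointwise moments of these fields of order $2$ and $4/3$, respectively, are bounded there. Let $J_\infty$ be the limit of the averages of $J$ given by (F1). As $J_\infty$ is constant in space,
\[
\limsup_{L\to\infty}\Big(\|\eta_R*E^L\|_2+\|\eta_R*J^L-\bar J^L\|_{4/3}\Big)\le\|\eta_R*E\|_2+2\|\eta_R*J-J_\infty\|_{4/3}.
\]
The right-hand side tends to zero as $R\to\infty$, by (F1) and Definition~\ref{def:field}.

Finally, we replace the configuration by the empty one if $\bar q^L>2$, and we translate it by an independent vector which is uniform in $[0,L)^d$. This produces a periodic ensemble and preserves the bounds above. In any fixed ball, its initial configuration agrees with an independent translate of the original sample with probability tending to one. Such a translate has law $\mu_0$.
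\end{proof}

\begin{thm}\label{thm:cauchy}
Let $d\ge2$, $\varepsilon\in[0,1)$, and let $\mu_0$ be a homogeneous distribution of finite energy. Then there is a homogeneous trajectory statistical solution $\rho$ with $\rho_0=\mu_0$ and $e(\rho_t)\le e(\mu_0)$ for almost every $t\ge0$. In particular, $\mu_0$-almost every configuration belongs to $\Pi_0\,\CalU$.
\end{thm}

\begin{proof}
We apply Theorem~\ref{thm:limit} to the ensembles of Lemma~\ref{lem:approx}. Continuity of $\Pi_0$ gives $\rho_0=\mu_0$. If $V\subset\CalU$ is a $\sigma$-compact set with $\rho(V)=1$, then $\Pi_0V$ is $\sigma$-compact and $\mu_0(\Pi_0V)=1$.
\end{proof}

\begin{remark}
A uniform field in the limit could also be removed by passing to an accelerated frame. The resulting solutions would no longer be limits of the finite systems, however. Lemma~\ref{lem:osc} shows that no such correction is needed.
\end{remark}

\section{Statistical solutions in thermal equilibrium}\label{sec:eq}

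Throughout this section, $\beta>0$ is fixed and constants may depend on it. We take $\kappa=0$, an integer $L\ge4$ and $N=L^d$. The canonical Gibbs measure $\mu_\beta^L$ has density proportional to $e^{-\beta H}$ on $(\T_L\times\R^d)^N$. It is homogeneous and, by Liouville's theorem, invariant under \eqref{eq:per}. We regard it as a measure on $X$.

\subsection{Existence}

\begin{lem}\label{lem:gibbs}
As $L\to\infty$, the ensembles with initial distribution $\mu^L_\beta$ satisfy (A1) and (A2).
\end{lem}

\begin{proof}
Let $U\ge0$ be the potential part of $H$. Consider the trial distribution which places one particle uniformly in each unit cube of the lattice, independently and with a random labelling. Its entropy relative to the uniform distribution is $\log(N^N/N!)\le N$, and its mean $W$-energy is at most $N\int W$. If $x_j$ lies in the cube $Q_j$, then $\eta(\cdot-x_j)-\one_{Q_j}$ is the divergence of a bounded field supported near $Q_j$. Hence $q-1=\diverg A$ with $|A|\le C$, and $\int|E|^2\le\int|A|^2\le CN$. The Gibbs variational principle now yields $\Ex\,U\le CN$ under $\mu^L_\beta$. The mean kinetic energy is $dN/(2\beta)$, so (A1) holds.

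The velocities are independent centred Gaussians, independent of the positions. For $R+1\le L$ and every $t$, we thus have
\[
\|J_R(t)\|_2^2=\frac d\beta\int(\eta*\eta_R)^2\,dx\le CR^{-d},\qquad\|\bar J\|_2^2=\frac{d}{\beta}L^{-d}.
\]
The two identities \eqref{eq:osc} now show that
\[
\sup_{0\le t\le1}\|E_R(t)-E_R(0)\|_{8/7}+\Big\|\int_0^1\eta*E_R\,dt\Big\|_{8/7}\le CR^{-1/2}.
\]
Therefore $\|\eta*E_R(0)\|_{8/7}\le CR^{-1/2}$. Since
\[
\|E_R-\eta*E_R\|_2\le\|\eta_R-\eta*\eta_R\|_{L^1}\|E\|_2\le C/R,
\]
(A2) follows.
\end{proof}

\begin{thm}\label{thm:gibbs}
The family $(\mu_\beta^L)_L$ is relatively compact. Let $\mu_\beta$ be its weak limit along some sequence $L_n\to\infty$. Then $\mu_\beta$ has finite energy. Along a subsequence, the laws of the periodic equilibrium dynamics converge to a homogeneous trajectory statistical solution $\rho$ which is invariant under time shifts and satisfies $\rho_t=\mu_\beta$ for all $t\ge0$.
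\end{thm}

\begin{proof}
This follows from Lemma~\ref{lem:gibbs} and Theorem~\ref{thm:limit}, as the time shifts and the maps $\Pi_t$ are continuous.
\end{proof}

\subsection{Uniqueness}

Let $w=\one_{B_1}$ if $\varepsilon>0$, and $w(x)=|x|^{-d}\one_{B_1}(x)$ if $\varepsilon=0$. Then
\begin{equation}\label{eq:lip}
|\nabla W(a)-\nabla W(b)|\le C\big(w(a)+w(b)\big)|a-b|.
\end{equation}
This is clear for $\varepsilon>0$. For $\varepsilon=0$ and $0<|a|\le|b|$ with $|a|<1$, we use the mean value theorem if $|a-b|\le|a|/2$, and the bound $|\nabla W(x)|\le C|x|^{1-d}$ otherwise. We put $M_j=\sum_{k\ne j}w(x_j-x_k)$.

\begin{defi}\label{def:yud}
A homogeneous trajectory statistical solution $\rho$ is of \emph{Yudovich type} if the initial positions are almost surely distinct and if for every $T$ there is a constant $C$ such that, for almost every $t\le T$, the measure $\rho_t$ has finite energy and satisfies
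\begin{equation}\label{eq:yud}
\langle|v_j|^4\rangle\le C,\qquad\|q\|_p\le Cp,\qquad\langle M_j^p\rangle^{1/p}\le Cp^2\qquad\text{for all }p\ge2 .
\end{equation}
\end{defi}

\begin{lem}\label{lem:corr}
Suppose that $\varepsilon>0$ or $d\ge4$. Then $\mu_\beta$ satisfies \eqref{eq:yud}, and its positions are almost surely distinct.
\end{lem}

\begin{proof}
We first work with $\mu^L_\beta$ and write $U=\sum_{i<j}g_L(x_i-x_j)$. Let $\psi$ be $\eta$ or $\theta$. The function $g-\psi*g$ is non-negative and compactly supported, and $g_L-\psi*g_L$ is its periodization minus the constant $L^{-d}\int(g-\psi*g)$. Put $\widetilde W=g-\theta*g$. This function is bounded below by a positive constant on $\overline B_{1/2}$, and it equals $W$ if $\varepsilon=0$.

Displace the first $k$ particles independently according to $\eta$. At most $kN$ pairs are affected, and $N=L^d$. The average of $U$ over these displacements is therefore at most
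\[
U-\sum_{i<j\le k}\widetilde W(x_i-x_j)+Ck .
\]
We apply Jensen's inequality to $e^{-\beta U}$ and integrate over the other particles. For the $k$-point correlation function $c_k$ of the positions, this gives
\begin{equation}\label{eq:corr}
c_k\le C^ke^{-\beta\sum_{i<j\le k}\widetilde W(x_i-x_j)}\,\big(\eta^{\otimes k}*c_k\big)\le C^km_k\,e^{-\beta\sum_{i<j\le k}\widetilde W(x_i-x_j)},
\end{equation}
where $m_k=\Ex\,q(0)^k<\infty$. In the second step we used $\eta^{\otimes k}*c_k\le\Ex\prod_iq(x_i)$ and H\"older's inequality.

Let $n$ be the number of particles in a fixed cube of diameter $1/2$. By covering and homogeneity, $m_k\le C^k\Ex\,n^k$. Moreover,
\[
n^k\le2^k\,n(n-1)\cdots(n-k+1)+(2k)^k .
\]
Integrating \eqref{eq:corr} over the cube, we thus obtain
\[
m_k\le C^ke^{-ck(k-1)}m_k+(Ck)^k .
\]
For large $k$ the first term can be absorbed. Hence $m_k\le(Ck)^k$ for all $k$, uniformly in $L$. In particular, $c_2\le C$.

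If $\varepsilon=0$, let $S_j=\sum_{i\ne j}W(x_j-x_i)$. We expand $e^{aS_j}=\prod_{i\neq j}\big(1+(e^{aW(x_j-x_i)}-1)\big)$ and use \eqref{eq:corr}:
\[
\langle e^{aS_j}\rangle\le\sum_{k\ge0}\frac{(C(k+1))^{k+1}}{k!}\Big(\int_{B_1}(e^{aW}-1)e^{-\beta W}\,dx\Big)^k .
\]
The integral tends to zero with $a$, so the series converges for some $a>0$ independent of $L$.

The bounds on $m_k$, on $\langle e^{aS_j}\rangle$ and on the Gaussian moment $\langle|v_j|^4\rangle$ pass to $\mu_\beta$ by lower semicontinuity. So does the bound $Cr^d$ on the mean number of pairs per unit volume at distance less than $r$, which shows that the positions are distinct. Let $n_j$ be the number of particles at distance less than $1$ from $x_j$. The bound on $m_k$ yields $\langle n_j^p\rangle^{1/p}\le Cp$. If $\varepsilon>0$, then $M_j\le n_j$. If $\varepsilon=0$ and $d\ge4$, then $d/(d-2)\le2$, so that $w\le C(W^2+\one_{B_1})$ and $M_j\le C(S_j^2+n_j)$. In both cases \eqref{eq:yud} follows.
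\end{proof}

\begin{thm}\label{thm:unique}
Let $\rho$ and $\rho'$ be trajectory statistical solutions of Yudovich type with the same initial distribution $\mu_0$. Then $\rho=\rho'=S\mu_0$ for a measurable map $S:X\to\CalX$ with $\Pi_0S(\omega)=\omega$ for $\mu_0$-almost every $\omega$.
\end{thm}

\begin{proof}
Disintegrate both measures with respect to $\Pi_0$, and draw $\xi$ and $\xi'$ independently given the common initial configuration. By uniqueness of disintegrations, the joint law is homogeneous. We match the particles by their initial positions and put $y_j=\gamma_j-\gamma_j'$. By (F4), the bracket $\langle\cdot\rangle$ may be computed with the positions of either system at any time, and $\langle1\rangle=1$. Fix $T$. Steps 1 to 3 refer to a fixed time $t\le T$ outside a null set.

\emph{Step 1: the gradient of the field.} By \eqref{eq:KR}, $\nabla(E-\eta_R*E)=-\nabla^2K_R*q$. The convolution with $\nabla^2K_R$ has a compactly supported kernel, and by (F2) its norm on $L^p(\R^d)$ is at most $Cp$ for $p\geq2$. We apply it to $q$ cut off to a large cube, take expectations and divide by the volume. As the cube grows, this gives $\|\nabla(E-\eta_R*E)\|_p\le Cp\|q\|_p$. Since $\|\nabla\eta_R*E\|_2\to0$, Fatou's lemma yields $\|\nabla E\|_p\le Cp^2$. By (F1), the field $b=\CalM|\nabla E|$ satisfies the same bound. Define
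\[
\Theta_j=1+M_j+M_j'+(\eta*b)(\gamma_j)+(\eta*b)(\gamma'_j).
\]
By Jensen's inequality and (F4), $\langle(\eta*b)(\gamma_j)^p\rangle\le\|q\|_2\|b\|_{2p}^p$, and likewise for $\gamma_j'$. Hence
\begin{equation}\label{eq:Theta}
\langle\Theta_j^p\rangle^{1/p}\le Cp^2\qquad\text{for all }p\ge2 .
\end{equation}

\emph{Step 2: the difference of the fields.} For weights $a_j\ge0$ and a homogeneous field $f\ge0$, (F4) and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
\langle a_j(\eta*f)(\gamma_j)\rangle\le\|f\|_2\,\langle a_j^2(\eta*q)(\gamma_j)\rangle^{1/2}\le C\|f\|_2\,\langle\Theta_ja_j^2\rangle^{1/2},
\end{equation}
because $(\eta*q)(\gamma_j)\le C(1+M_j)$. The same estimate holds with $\gamma_j'$.

Let $\Phi=E-E'$ and $u_R=-K_R*(q-q')$. These fields are homogeneous and square integrable, and $\nabla u_R=\Phi-\eta_R*\Phi$ by \eqref{eq:KR}. We integrate by parts and use (F4), (F3), \eqref{eq:CS} and (F1), in this order:
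\begin{align*}
\Ex[\Phi\cdot\nabla u_R]&=-\Ex[u_R(q-q')]=-\big\langle(\eta*u_R)(\gamma_j)-(\eta*u_R)(\gamma'_j)\big\rangle\\
&\le C\big\langle|y_j|\,\big((\eta*\CalM|\nabla u_R|)(\gamma_j)+(\eta*\CalM|\nabla u_R|)(\gamma'_j)\big)\big\rangle\\
&\le C\|\Phi\|_2\,\langle\Theta_j|y_j|^2\rangle^{1/2}.
\end{align*}
The left-hand side tends to $\|\Phi\|_2^2$ as $R\to\infty$, by (F1) and Definition~\ref{def:field}. Therefore
\begin{equation}\label{eq:Phi}
\|\Phi\|_2\le C\langle\Theta_j|y_j|^2\rangle^{1/2}.
\end{equation}

\emph{Step 3: the difference of the forces.} By \eqref{eq:force}, \eqref{eq:lip} and (F3),
\[
|\ddot y_j|\le C\sum_{k\ne j}\big(w(\gamma_j-\gamma_k)+w(\gamma_j'-\gamma_k')\big)|y_k|+C\Theta_j|y_j|+(\eta*|\Phi|)(\gamma_j').
\]
We multiply by $|\dot y_j|$ and take the bracket. For the sum over $k$, we use the Cauchy--Schwarz inequality and the symmetry in (F4). For the last term, we use \eqref{eq:CS} and \eqref{eq:Phi}. The result is
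\begin{equation}\label{eq:diff}
\langle|\dot y_j|\,|\ddot y_j|\rangle\le C\langle\Theta_j|y_j|^2\rangle^{1/2}\langle\Theta_j|\dot y_j|^2\rangle^{1/2}.
\end{equation}

\emph{Step 4: conclusion.} For $p\ge2$, let $z_j^2=p^2|y_j|^2+|\dot y_j|^2$ and $D(t)=\langle z_j^2\rangle$. The bound on the velocities in \eqref{eq:yud} gives $\langle z_j^4\rangle^{1/4}\le Cp$ for almost every $t\le T$. By interpolation,
\[
D\le\big\langle z_j^{2p/(p-1)}\big\rangle^{(p-1)/p}\le D^{1-2/p}\,\langle z_j^4\rangle^{1/p}\le CD^{1-2/p}.
\]
Together with \eqref{eq:diff}, \eqref{eq:Theta} and H\"older's inequality, this implies
\[
D(t)\le\int_0^t\Big(pD+\frac Cp\langle\Theta_jz_j^2\rangle\Big)\,ds\le C_1p\int_0^tD^{1-2/p}\,ds,
\]
with $C_1$ independent of $p$. Hence $\langle|\dot y_j(t)|^2\rangle\le D(t)\le(2C_1t)^{p/2}$. Letting $p\to\infty$, we find that the two systems agree almost surely for $t<1/(2C_1)$. Finitely many repetitions reach $T$, and $T$ was arbitrary.

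So $\xi=\xi'$ almost surely. As they are conditionally independent given the initial configuration $\omega$, both conditional laws are the same Dirac mass $\delta_{S(\omega)}$.
\end{proof}

\begin{thm}\label{thm:flow}
Suppose that $\varepsilon>0$ or $d\ge4$, and let $\mu^{L_n}_\beta\to\mu_\beta$ with $L_n\to\infty$. Then there is exactly one trajectory statistical solution of Yudovich type with initial distribution $\mu_\beta$, and the periodic equilibrium dynamics converge to it along the whole sequence $(L_n)$. It has the form $S\mu_\beta$. The maps $T_t=\Pi_t\circ S$ preserve $\mu_\beta$ and satisfy $T_{t+s}=T_t\circ T_s$ almost everywhere for all $s,t\ge0$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:gibbs} and Lemma~\ref{lem:corr}, every subsequence of the periodic dynamics has a further subsequence converging to a solution of Yudovich type with marginals $\mu_\beta$. By Theorem~\ref{thm:unique}, all these limits equal the same measure $\rho=S\mu_\beta$. We have $\xi=S(\Pi_0\xi)$ for $\rho$-almost every $\xi$. Since $\rho$ is invariant under time shifts, the shift of $\xi$ by $s$ almost surely equals $S(\Pi_s\xi)$. Applying $\Pi_t$ gives the last assertion.
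\end{proof}

\begin{remark}
For point charges in $d=3$, the argument of Lemma~\ref{lem:corr} only gives $\langle M_j^p\rangle^{1/p}\le Cp^3$. This is not enough for Step~4, and the bound in $d=2$ is weaker still. In these two cases, Theorems~\ref{thm:cauchy} and~\ref{thm:gibbs} settle the existence of the dynamics in and out of equilibrium, but its uniqueness remains open.
\end{remark}

\end{document}
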